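\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\NN}{\mathbf N}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\PP}{\mathcal P}
\newcommand{\VV}{\mathcal V}
\newcommand{\w}{\mathbf w}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\GL}{GL}
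\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Periodic Continued Fractions, Atkin--Lehner Involutions, and the Gauss--Kuzmin Law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arnold conjectured that the partial quotients in the period of a typical quadratic irrational follow the Gauss--Kuzmin law. We prove this for almost all square roots $\sqrt{a/b}$, ordered by discriminant, and for almost all solutions of $x-1/x=a/b$, ordered by height. For almost every discriminant, we prove it for almost all classes in every coset of the $2$-torsion subgroup of the class group. For the roots of $Ax^2+Bx+C$ with $A$ fixed, we prove it up to an error that tends to $0$ as $A\to\infty$ through a set of density one. The case $A=1$ remains open.

The results are unconditional and use no lower bound for fundamental units. They follow from a rigidity theorem with no entropy hypothesis: a measure invariant under the geodesic flow, and under the Atkin--Lehner involutions at a random set of primes, projects to Haar measure.
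\end{abstract}

\maketitle

\section{Introduction}

Lagrange showed that every real quadratic irrational $\xi$ has a periodic continued fraction (PCF)
\[
\xi=[b_1,\ldots,b_N,\overline{a_1,\ldots,a_k}].
\]
Throughout, the continued fraction is the regular one and $k=k(\xi)$ is minimal. Brock, Elkies, and Jordan \cite{BEJ} fix the polynomial $Ax^2+Bx+C$ and the type $(N,k)$, and find the PCFs over a ring of $S$-integers as integral points on a variety. Here we work over $\Z$, leave the type free, and ask what the period looks like for a typical polynomial.

For a finite word $\w$ in the positive integers, let $\fr_\w(\xi)$ be the frequency with which $\w$ occurs in the sequence $\overline{a_1,\ldots,a_k}$. Let $\mu_G(\w)$ be the measure, for $dx/((1+x)\log 2)$, of the set of numbers $[0,\w,\ldots]$. This is the frequency of $\w$ in almost every real number. We call $\xi$ \emph{$(\w,\eps)$-typical} if $|\fr_\w(\xi)-\mu_G(\w)|\le\eps$. An ordered family of quadratic irrationals \emph{obeys the Gauss--Kuzmin law} if, for every $\w$ and every $\eps>0$, its $(\w,\eps)$-typical members have density one. In that case the mean of $\fr_\w$ over the family tends to $\mu_G(\w)$.

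Arnold's experiments \cite{Ar1,Ar2} with square roots and with the roots of $x^2+Bx+C$ lead to the following.

\begin{problem}\label{problem}
Do the square roots of rational numbers obey the Gauss--Kuzmin law? Do the roots of $Ax^2+Bx+C$, for $A$ fixed and $(B,C)$ in a growing disc?
\end{problem}

Lerner \cite{Le} answered the second question for partial quotients in fixed positions, and left the statistics of the whole period open. (He also mentions unpublished work of Bykovski\u\i's school, which we have not seen.) The law is known for the family of \emph{all} periods ordered by geodesic length \cite{Pol,Us}. By Duke's theorem \cite{Du} it is also known for all the periods of one large discriminant $D$ taken together. Duke's theorem has been extended to large subcollections \cite{AE} and to cosets of subgroups whose index is a small power of $D$ \cite{HM,Pop}. For multiples and Hecke neighbors of a fixed number, see \cite{AS,Aka,AG}.

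The families of Problem \ref{problem} have only $D^{o(1)}$ members of each discriminant. Einsiedler, Lindenstrauss, Michel, and Venkatesh conjecture rigid behavior for closed geodesics of length at least $D^\rho$ \cite[Conjecture 1.11]{ELMV1}, and note that the Riemann hypothesis for $L$-functions gives this when $\rho>1/4$. But no bound of the shape $D^\rho$ is known for the regulators of infinitely many real quadratic fields. So even that conjecture would not settle the problem.

We prove the following, with no information on the size of regulators.
\begin{enumerate}
\item The numbers $\sqrt{a/b}$, ordered by $ab$, obey the Gauss--Kuzmin law (Theorem \ref{sqrt}).
\item The solutions of $x-1/x=a/b$, ordered by $\max(a,b)$, obey it (Theorem \ref{recip}).
\item For almost all $D$, almost all classes in \emph{every} coset of $\Cl(D)[2]$ are $(\w,\eps)$-typical (Theorem \ref{cosets}). Such a coset usually has about $(\log D)^{\log 2}$ elements.
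\item For fixed $A$, the upper density of the $(B,C)$ for which $Ax^2+Bx+C$ has an atypical root is as small as we please, for all $A$ outside a set of density zero (Theorem \ref{leading}).
\end{enumerate}
This answers the first question of Problem \ref{problem}, and the second asymptotically in $A$. We do not settle the second question for any single $A$, and in particular not for Arnold's case $A=1$. We obtain no rates of convergence. Exceptions do occur: the numbers in (2) give Sarnak's reciprocal geodesics \cite{Sa}, infinitely many of which have uniformly bounded partial quotients \cite{BK}.

Each of these families is made up of \emph{cubes} $(m\xi)_{m\mid n}$ or $(m^2\xi)_{m\mid n}$. Our main result, Theorem \ref{main}, concerns squarefree $n$ with a typical set of prime factors. It says that for \emph{every} $\xi$, almost every member of the cube is either $(\w,\eps)$-typical or has very large partial quotients on average. Theorem \ref{large} shows that the second alternative occurs for only $O(X^{9/10})$ discriminants up to $X$.

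A limit of cubes is a measure invariant under the geodesic flow and under one involution for each prime in a sparse random set. Theorem \ref{rigid} says that such a measure projects to Haar measure. The plan of its proof comes from arithmetic quantum unique ergodicity. To exclude zero entropy we count Hecke returns, following Bourgain and Lindenstrauss \cite{BL}; see \cite{EL2} for related adelic theorems. The new difficulty is that we have only one Hecke neighbor at each prime, and only about $\log\log Q$ primes up to $Q$. We overcome it by showing that a set of dimension zero returns to itself at almost none of the primes inert in a suitable quadratic field (Proposition \ref{returns}). The rest is Lindenstrauss's low entropy method \cite{Li}. His theorem is stated for finitely many primes, so we carry out his argument for our involutions in an appendix.

\section{Periodic Continued Fractions and Lattices}\label{lattices}

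Let $K\subset\R$ be a real quadratic field, with conjugation $x\mapsto\bar x$. By Serret's theorem, the period of $\xi\in K\setminus\Q$ depends only on the lattice $\Z+\Z\xi$ up to multiplication by $K^\times$. So we may speak of the period of a lattice in $K$. We may also speak of the period of a class in the class group $\Cl(D)$ of the order $\OO_D$ of discriminant $D$. Put
\[
L(\xi)=\frac1k\sum_{i=1}^k\log a_i .
\]
Fix $\kappa\in\{1,2\}$.

\begin{definition}
Let $n$ be squarefree. A \emph{$\kappa$-cube of level $n$} is an indexed family $(m^\kappa\xi)_{m\mid n}$, where $\xi$ is a real quadratic irrational.
\end{definition}

\begin{lemma}\label{cube}
Let $\fa\subset K$ be a lattice. For each prime $p\mid n$, let $\fa_p\subset\fa$ be a sublattice with cyclic quotient of order $p^\kappa$. Then the lattices $\fa_m=\fa\cap\bigcap_{p\mid m}\fa_p$, for $m\mid n$, have the periods of a $\kappa$-cube.
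\end{lemma}

\begin{proof}
Since $\fa/\fa_n$ is cyclic of order $n^\kappa$, there is a basis $\omega_1,\omega_2$ of $\fa$ with $\fa_n=\Z\omega_1+\Z n^\kappa\omega_2$. The only intermediate lattice of index $m^\kappa$ is $\Z\omega_1+\Z m^\kappa\omega_2$. Take $\xi=\omega_2/\omega_1$.
\end{proof}

\subsection{The geodesic flow}
Let $\XX=\PGL_2(\Z)\backslash\PGL_2(\R)$ be the space of lattices of row vectors in $\R^2$ up to scaling. Put
\[
g_t=\begin{bmatrix}e^t&0\\0&1\end{bmatrix},\qquad u_s=\begin{bmatrix}1&0\\s&1\end{bmatrix},\qquad U=\{u_s: s\in\R\},
\]
so that $u_sg_t=g_tu_{e^ts}$. A lattice with a nonzero vector on a coordinate axis has a divergent half-orbit under $g_t$. Such lattices form a null set for every finite $g_t$-invariant measure.

The other lattices have the following classical description; see \cite{Se} and \cite[\S9.6]{EW}. Let $\Sigma=\NN^\Z\times\{\pm1\}$, where $\NN=\{1,2,\ldots\}$. Let $T$ shift the sequence and change the sign. For $\sigma=((a_i),\epsilon)\in\Sigma$ put
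\[
\alpha=[0,a_1,a_2,\ldots],\quad \beta=[0,a_0,a_{-1},\ldots],\quad
M(\sigma)=\begin{bmatrix}1&\epsilon\beta\\ \alpha&-\epsilon\end{bmatrix},\quad
\tau(\sigma)=\log\frac{a_1+\beta}{\alpha}.
\]
Then
\begin{equation}\label{shift}
M(\sigma)g_{\tau(\sigma)}=(a_1+\beta)\begin{bmatrix}a_1&1\\1&0\end{bmatrix}M(T\sigma).
\end{equation}
Every lattice with no nonzero vector on an axis is, up to scaling, uniquely of the form $\Z^2M(\sigma)g_t$ with $0\le t<\tau(\sigma)$. We have
\begin{equation}\label{roof}
2\log a_1<\tau<2\log(a_1+1),\qquad \tau+\tau\circ T>\log 2 .
\end{equation}
So a finite $g_t$-invariant measure has the form $d\lambda\,dt$ for a unique finite $T$-invariant measure $\lambda$, its \emph{section measure}. For Haar measure, the law of $(a_i)$ is proportional to the two-sided extension of $\mu_G$, which is ergodic.

A lattice $\fa\subset K$ gives the lattice $\{(x,\bar x):x\in\fa\}$ in $\R^2$. Its $g_t$-orbit is closed. Along this orbit $\alpha$ is the ratio of the elements of a basis of $\fa$, so $(a_i)$ repeats the period of $\fa$.

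\subsection{Atkin--Lehner involutions}
Let $\YY$ be the space of tuples $(\Lambda,(\Lambda_p)_p)$ up to scaling. Here $\Lambda$ is a lattice in $\R^2$ and, for every prime $p$, $\Lambda_p$ is a sublattice with cyclic quotient of order $p^\kappa$. This space is an inverse limit of finite covers of $\XX$. Define $\iota_p:\YY\to\YY$ by the replacements
\[
\Lambda\mapsto\Lambda_p,\qquad \Lambda_p\mapsto p^\kappa\Lambda,\qquad \Lambda_q\mapsto\Lambda_p\cap\Lambda_q\quad(q\ne p).
\]
The $\iota_p$ are commuting involutions, and they commute with $\PGL_2(\R)$. For squarefree $m$ we write $\iota_m=\prod_{p\mid m}\iota_p$.

Let $\PP$ be the compact space of all sets of primes, and let $\Omega=\PP\times\YY$. Write $\pi:\Omega\to\XX$ for the projection. Define a homeomorphism $W_p$ of $\Omega$ by
\[
W_p(P,y)=\begin{cases}(P,\iota_py)&\text{if }p\in P,\\ (P,y)&\text{if }p\notin P.\end{cases}
\]

Writing the $\Lambda_p$ in the basis given by the rows of $M(\sigma)$ gives a point $f$ of the compact space $F=\prod_p\mathbb P^1(\Z/p^\kappa\Z)$. So the flow on $\Omega$ has the section $\hat\Sigma=\PP\times\Sigma\times F$, with the same return time $\tau$. By \eqref{shift}, the return map acts on $F$ through a matrix that depends only on $a_1$. We denote the return map by $T$ again.

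\begin{lemma}\label{compact}
Let $\nu_j$ be $g_t$-invariant measures on $\Omega$ of mass at most $1$, with section measures $\lambda_j$. Along a subsequence, the $\lambda_j$ converge against bounded continuous functions to the section measure $\lambda$ of a finite invariant measure $\nu$. Along the same subsequence, $\nu_j\to\nu$ against compactly supported continuous functions.
\end{lemma}

\begin{proof}
By \eqref{roof} the masses of the $\lambda_j$ are bounded, and $\lambda_j\{a_i\ge x\}\le1/(2\log x)$ for $x>1$. So the $\lambda_j$ are tight. A limit $\lambda$ is $T$-invariant and has $\int\tau\,d\lambda\le1$.

For $\phi\in C_c(\Omega)$, the integral of $\phi$ along the flow from time $0$ to time $\tau$ is a continuous function on $\hat\Sigma$. It remains to see that this function is bounded. After scaling to covolume $1$, the second row of $M(\sigma)g_t$ has squared length at most $2e^{t-\tau}+e^{-t}$. So the integrand vanishes unless $t$ or $\tau-t$ is $O_\phi(1)$.
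\end{proof}

\begin{remark}
The measures $\nu_j$ may lose mass in the limit, but the $\lambda_j$ cannot. This is why we can determine the statistics of partial quotients without excluding escape of mass.
\end{remark}

\section{Large Partial Quotients}

A collection of many closed geodesics of small discriminant cannot spend almost all its time near the cusp; compare \cite{ELMV2}. We need the following form of this principle.

\begin{theorem}\label{large}
There is an absolute constant $L_0$ with the following property. For all but $O(X^{9/10})$ discriminants $D\le X$, every quadratic irrational $\xi$ of discriminant $D$ has $L(\xi)\le L_0$.
\end{theorem}

For these $D$, every period has length comparable to the regulator of $\OO_D$, by \eqref{roof}. See \cite{Go} for earlier estimates of this ratio.

\begin{proof}
Let $N=X^{1/2}$ and $\ell=\lfloor c\log N\rfloor$, where $c>0$ is small. Let $E$ be the set of irrational $\alpha\in(0,1)$ whose $\ell$-th convergent has denominator $q_\ell>N^2$.

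Let $1\le Y\le N^2$. For $\alpha\in E$, let $p_j/q_j$ be the last convergent with $q_j\le Y$. Then $j<\ell$ and $|\alpha-p_j/q_j|<1/(q_jY)$. Since $q_j\ge a_1\cdots a_j$, the number of intervals of a grid of mesh $Y^{-2}$ that meet $E$ is at most
\begin{equation}\label{cover}
\sum_{p_j/q_j}\frac{4Y}{q_j}\le 4Y^{1.01}\sum_{j<\ell}\zeta(1.01)^j\ll YN^{1/25},
\end{equation}
provided $c$ is small enough.

Take $L_0=3/c$, and suppose that $L(\xi)>L_0$. For large $N$, some $\ell$ consecutive terms of $\overline{a_1,\ldots,a_k}$ have product greater than $N^2$. Rotating the period, we get a number $[0,\overline{a_1,\ldots,a_k}]\in E$ of discriminant $D$. Its reciprocal is reduced, so its minimal polynomial has coefficients at most $N$ in absolute value. It therefore suffices to show that $O(N^{9/5})$ primitive irreducible quadratics of height at most $N$ have a root in $E$.

Choose $Y\asymp N^{5/4}$ and $Z\asymp N^{7/4}$ to be powers of $2$. Call the dyadic intervals of length $Y^{-2}$ \emph{coarse}, and those of length $Z^{-2}$ \emph{fine}. Let $I$ be a coarse interval that meets $E$, and let $s_I$ be the number of fine intervals in $I$ that meet $E$. We claim that the number of our polynomials with a root in $I\cap E$ is
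\begin{equation}\label{claim}
\ll N^3Y^{-2}+s_I+N^2Z^{-1}s_I^{1/2}.
\end{equation}
By \eqref{cover} and Cauchy--Schwarz, the sum of \eqref{claim} over $I$ is
\[
\ll N^{1/25}\bigl(N^3/Y+Z+N^2(Y/Z)^{1/2}\bigr)\ll N^{7/4+1/25},
\]
which is enough.

To prove \eqref{claim}, regard polynomials as vectors in $\R^3$ and fix $x_I\in I$. Our polynomials $h$ have height at most $N$ and satisfy $|h(x_I)|\le3NY^{-2}$. These conditions define a symmetric convex body of volume $O(N^3Y^{-2})$. If our polynomials span $\R^3$, the number of integer points in the body is bounded by a constant times its volume. If they span a line, there are at most two of them.

Suppose that they span a plane $\Pi$, with primitive integer normal vector $\mathbf n=(n_0,n_1,n_2)$. For $h,h'\in\Pi$ we have $h\times h'=r\mathbf n$ with $r\in\R$, and their resultant as quadratics is
\[
\Res(h,h')=r^2(n_1^2-n_0n_2).
\]
The integer $n_1^2-n_0n_2$ is nonzero, because $\Pi$ contains two coprime quadratics. So $\mathbf n\times(1,x,x^2)$ is never zero, and it spans the line of polynomials in $\Pi$ that vanish at $x$. Let $\theta(x)$ be a continuous choice of the angle of this line in $\Pi$.

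Unit vectors $h,h'\in\Pi$ that vanish at $x,x'\in[0,1]$ satisfy $\Res(h,h')\ll|x-x'|$. Hence
\[
|\sin(\theta(x)-\theta(x'))|\ll|\mathbf n|\,|x-x'|^{1/2}.
\]
The derivative $\theta'$ is a rational function of bounded degree. The total variation of $\theta$ is at most $2\pi$, since a nonzero polynomial in $\Pi$ has at most two roots. It follows that
\begin{equation}\label{variation}
\int_J|\theta'|\ll|\mathbf n|\,|J|^{1/2}
\end{equation}
for every interval $J\subset[0,1]$. Since $|\theta'|$ has $O(1)$ intervals of monotonicity, \eqref{variation} then holds for every measurable $J\subset[0,1]$.

The lattice $\Pi\cap\Z^3$ has covolume $|\mathbf n|$. So distinct lines through its vectors of length $O(N)$ make an angle $\gg|\mathbf n|N^{-2}$. A fine interval $J$ therefore contains roots of $O(1+N^2|\mathbf n|^{-1}\int_J|\theta'|)$ of our polynomials. Summing over the $s_I$ fine intervals, and applying \eqref{variation} to their union, gives \eqref{claim}.
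\end{proof}

\section{Measures Invariant under Atkin--Lehner Involutions}

\begin{definition}
A probability measure $\fm$ on $\PP$ is \emph{admissible} if the events $p\in P$ are independent and $\fm\{P: p\in P\}\gg1/p$ for all large primes $p\equiv1\pmod4$.
\end{definition}

For such a measure, $P$ is almost surely infinite.

\begin{theorem}\label{rigid}
Let $\nu$ be a finite measure on $\Omega$ that is invariant under $g_t$ and under every $W_p$. Suppose that its projection to $\PP$ is absolutely continuous with respect to an admissible measure. Then $\pi_*\nu$ is a multiple of Haar measure.
\end{theorem}

The first step is the following dichotomy, which is proved in the appendix.

\begin{proposition}\label{dichotomy}
Let $\nu$ be a finite measure on $\Omega$ that is invariant under $g_t$ and every $W_p$, and for which $P$ is almost surely infinite. Then $\nu=\nu'+\nu''$, where both terms are invariant under $g_t$ and every $W_p$, the measure $\nu'$ is $U$-invariant, and $\nu''$ is carried by a Borel set that meets each $U$-orbit at most once.
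\end{proposition}

The rest of this section shows that $\nu''=0$ under the hypotheses of Theorem \ref{rigid}.

\begin{lemma}\label{entropy}
Let $\nu\neq0$ be a finite $g_t$-invariant measure on $\Omega$, carried by a Borel set that meets each $U$-orbit at most once. Under the normalized section measure, the process $(a_i)$ has entropy zero.
\end{lemma}

\begin{proof}
Replace the carrying set by the set of points whose $g_t$-orbit lies in it for almost all $t$. The new set is conull and $g_t$-invariant, and it still meets each $U$-orbit at most once.

Suppose that two points of $\hat\Sigma$ have the same $P,\beta,\epsilon,f$, and have $\alpha_1\neq\alpha_2$. Then $M(\sigma_2)=M(\sigma_1)u_sg_t$ for some $t$, where $\epsilon s=(\alpha_1-\alpha_2)/(1+\alpha_2\beta)\ne0$. So the two points cannot both lie in our set. Hence $a_1$ is almost surely a measurable function of $(P,\beta,\epsilon,f)$.

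The entropy $H(a_1)$ is finite because $\log a_1$ is integrable. Let $h=H(a_1\mid\beta)$ be the entropy of the process. Consider the finite-valued variable $z_j=(P\cap[1,j],\epsilon,(f_p)_{p\le j})$. Given $a_1$, the variables $z_j$ and $z_j\circ T$ determine each other. Therefore
\[
nH(a_1\mid\beta,z_j)=H(a_1,\ldots,a_n\mid\beta,z_j)\ge nh-H(z_j).
\]
Letting $n\to\infty$ gives $h\le H(a_1\mid\beta,z_j)$. The right side tends to $0$ as $j\to\infty$, by martingale convergence.
\end{proof}

\subsection{Primes represented by binary forms}

\begin{lemma}\label{primes}
Fix $R\ge1$ and let $Q$ be large. Let $\phi$ be an integral binary quadratic form of discriminant $0<\Delta\le RQ^4$. Suppose that $\phi=l_1l_2$, where $l_1,l_2$ are real linear forms with $\max_i|l_i(v)|\ge1/R$ for all nonzero $v\in\Z^2$. Consider the primes $p\in[Q,2Q]$ such that
\[
\phi(v)=\pm p^\kappa,\qquad \max_i|l_i(v)|\le RQ^{\kappa/2}
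\]
for some primitive $v\in\Z^2$. Their number is $\ll_R Q^{1/2}+\Delta^{-1/4}Q/\log Q$.
\end{lemma}

\begin{proof}
Discard the $O(1)$ primes that divide $\Delta$. We may then assume that $\phi$ is primitive. Note that every $v$ as in the statement has $|l_1(v)|\asymp|l_2(v)|\asymp Q^{\kappa/2}$.

\underline{Case $\Delta$ a square.} Here $\phi=m_1m_2$, where $m_1=\rho l_1$ and $m_2=l_2/\rho$ are primitive integral linear forms. Since $p\nmid\Delta$ and $v$ is primitive, $p$ does not divide both $m_i(v)$. By symmetry we may assume that $m_1(v)=\pm1$. Then $|\rho|\ll Q^{-\kappa/2}$.

A primitive vector $v_0$ with $m_1(v_0)=0$ has $|m_2(v_0)|=\sqrt\Delta$. Thus $|\rho|\sqrt\Delta\ge1/R$, which gives $\Delta\gg Q$. Moreover $p^\kappa=|m_2(v)|$ lies in $O(1)$ residue classes modulo $\sqrt\Delta$. So there are $O(\Delta^{1/12}(1+Q/\sqrt\Delta))$ primes $p$, which suffices.

\underline{Case $\Delta$ not a square, $\kappa=1$.} We prove the stronger bound
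\begin{equation}\label{strong}
O(1+\Delta^{-1/3}Q/\log Q).
\end{equation}
The lower bound on $\max_i|l_i(v)|$ is automatic in this case. The region $\max_i|l_i|\le R\sqrt Q$ has area $\mathcal A\ll Q/\sqrt\Delta$, so it contains $O(1+\mathcal A)$ primitive vectors. This proves \eqref{strong} when $\Delta\ge(\log Q)^6$.

For smaller $\Delta$ we sieve. For squarefree $d$, the region contains $\mathcal A\,\delta(d)+O(d^2\sqrt Q)$ vectors with $d\mid\phi(v)$. Here $\delta$ is multiplicative, and $1-\delta(q)=(1-1/q)(1-\chi(q)/q)$ for primes $q$, where $\chi=(\frac\Delta\cdot)$. Selberg's sieve \cite[Theorem 4.1]{HR}, with the primes up to $z=Q^{1/20}$, bounds the count by
\[
O\Bigl(\mathcal A\prod_{q\le z}\Bigl(1-\frac1q\Bigr)\Bigl(1-\frac{\chi(q)}q\Bigr)+Q^{9/10}\Bigr).
\]
By the Siegel--Walfisz theorem the product is $\ll1/(L(1,\chi)\log Q)$. By Siegel's theorem $L(1,\chi)\gg\Delta^{-1/6}$. This proves \eqref{strong}.

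\underline{Case $\Delta$ not a square, $\kappa=2$.} Identify $\Z^2$ with an invertible ideal $\fb$ of $\OO_\Delta$, so that $\phi(v)=\pm\N(v)/\N\fb$. Then $l_1,l_2$ are multiples of the two real embeddings. Choose one $v$ for each $p$. Since $v$ is primitive, $v\OO_\Delta=\fb\fp^2$ for an ideal $\fp$ of norm $p$.

Call two such pairs $(v,\fp)$ and $(v_0,\fp_0)$ equivalent if $v=x^2v_0$ for some $x$ with $x\OO_\Delta=\fp\fp_0^{-1}$. There are at most $4|\Cl(\Delta)[2]|$ equivalence classes, and this is $O(\Delta^{1/12})$ by genus theory. Fix $(v_0,\fp_0)$ in one class and put $p_0=\N\fp_0$. For the other pairs in the class we have $x\in\fp_0^{-1}$, both conjugates of $x$ are $O(1)$, and $p=p_0|\N(x)|$. Now apply \eqref{strong} to the form $p_0\N$ on $\fp_0^{-1}$, which has discriminant $\Delta$, and sum over the classes.
\end{proof}

\subsection{Hecke returns to a set of dimension zero}

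\begin{proposition}\label{returns}
Let $\Sigma_0\subset\Sigma$ be compact and let $K$ be a real quadratic field. Suppose that the set of pairs $(\alpha,\beta)$ arising from $\Sigma_0$ has upper box dimension zero, and that every quadratic $\alpha$ arising from $\Sigma_0$ lies in $K$. Put
\[
E=\{\Z^2M(\sigma)g_t:\sigma\in\Sigma_0,\ 0\le t<\tau(\sigma)\}\subset\XX.
\]
Let $\mathcal S$ be the set of primes $p$ for which some $y\in\YY$ and $\iota_py$ both lie over $E$. Then the primes of $\mathcal S$ that are inert in $K$ have density zero among all primes.
\end{proposition}

\begin{proof}
For $\sigma,\sigma'\in\Sigma_0$ consider the plane
\[
V(\sigma,\sigma')=\{M(\sigma')\,\mathrm{diag}(x_1,x_2)\,M(\sigma)^{-1}:x_1,x_2\in\R\}\subset M_2(\R).
\]
It is a smooth function of $(\alpha,\beta,\alpha',\beta')$. So these planes form a compact subset $\VV$ of the Grassmannian, of upper box dimension zero. On every plane close enough to $\VV$ we can write $\det=l_1l_2$ with $\max_i|l_i(\gamma)|\asymp\|\gamma\|$, uniformly.

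If $p\in\mathcal S$, there is a primitive integer matrix $\gamma_p$ of determinant $\pm p^\kappa$ such that $\gamma_pM(\sigma)g_t$ is proportional to $M(\sigma')g_{t'}$. Here $\sigma,\sigma'\in\Sigma_0$ and $t,t'$ are bounded. Hence $\gamma_p\in V(\sigma,\sigma')$ and $\|\gamma_p\|\ll p^{\kappa/2}$.

Let $Q$ be large, and consider $p\in\mathcal S\cap[Q,2Q]$. Cover $\VV$ by $Q^{o(1)}$ balls of radius $Q^{-10}$, and assign $p$ to a ball containing its plane $V(\sigma,\sigma')$. The matrices $\gamma_p$ assigned to one ball have size $O(Q)$ and lie within $O(Q^{-9})$ of a fixed plane. The exterior product of any three is integral and of size $O(Q^{-7})$, so it vanishes. Thus these matrices span a line or a plane. A line accounts for only one prime, so the lines account for $Q^{o(1)}$ primes in all.

Let $\Pi$ be one of the planes that occur, and let $H$ be the covolume of $\Pi\cap M_2(\Z)$. The exterior product of two independent $\gamma_p$ has length at least $1$. Hence $\Pi$ is within $O(Q^{-8})$ of $\VV$. We have $1\le H\ll Q^2$, and the determinant is an integral form on $\Pi\cap M_2(\Z)$ of discriminant $\Delta\asymp H^2$.

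Distinct rational planes of covolume at most $2H$ are at distance $\gg H^{-2}\gg Q^{-4}$, as one sees from their Pl\"ucker vectors. Since $\VV$ has dimension zero, $O(H^{1/10})$ planes of covolume in $[H,2H]$ occur, uniformly in $Q$. Apply Lemma \ref{primes} and sum over dyadic $H$. The planes of covolume at least $H_0$ account for
\begin{equation}\label{tail}
O\bigl(Q^{7/10}+H_0^{-2/5}Q/\log Q\bigr)
\end{equation}
primes.

There are finitely many rational planes of covolume less than $H_0$. So for large $Q$, any that occurs belongs to $\VV$, say $\Pi=V(\sigma,\sigma')$. The singular matrices in $\Pi$ form two lines defined over $\Q(\sqrt\Delta)$. The nonzero matrices on one of these lines have kernel spanned by the column $(1,\alpha)^{\mathsf T}$. Thus the irrational number $\alpha$ lies in $\Q(\sqrt\Delta)$, and so $\Q(\sqrt\Delta)=K$. A prime $p\nmid2\Delta$ that divides the value of the form at a primitive vector must split in $K$. So for large $Q$ these planes account for no inert primes. Since $H_0$ in \eqref{tail} is arbitrary, the proposition follows.
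\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Write $\nu=\nu'+\nu''$ as in Proposition \ref{dichotomy}, and suppose that $\nu''\ne0$. The flow and the involutions preserve the field $\Q(\alpha)$. Restrict $\nu''$ to one of the countably many invariant sets on which this field is a given quadratic field, or is not quadratic. After normalizing, we may assume that $\nu''$ is a probability measure, and that for some real quadratic field $K$, almost every $\alpha$ is either in $K$ or not quadratic.

We apply Lemma \ref{entropy} and the Shannon--McMillan--Breiman theorem for countable partitions of finite entropy, to both $T$ and $T^{-1}$. For almost every $\sigma$, the cylinders given by $(a_1,\ldots,a_n)$ and by $(a_{1-n},\ldots,a_0)$ have section measure $e^{-o(n)}$. By Egorov's theorem this holds uniformly on a compact set $\Sigma_0$. We can choose $\Sigma_0$ so that its quadratic values of $\alpha$ lie in $K$, and so that the associated set $E$ has $\nu''(\pi^{-1}E)>1/2$. The values of $\alpha$ and of $\beta$ on $\Sigma_0$ are covered by $e^{o(n)}$ intervals of length $2^{1-n}$. So Proposition \ref{returns} applies.

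Disintegrate $\nu''$ over $\PP$. Almost every fiber measure $\nu''_P$ is invariant under $\iota_p$ for all $p\in P$. For a set of $P$ of positive measure, $\nu''_P$ gives mass more than $1/2$ to the set of points over $E$. That set then meets its image under $\iota_p$ for every $p\in P$, so $P\subset\mathcal S$.

The primes $p\equiv1\pmod4$ that are inert in $K$ have density $1/4$. By Proposition \ref{returns}, the sum of $1/p$ over those outside $\mathcal S$ diverges. So the event $P\subset\mathcal S$ has probability zero for every admissible measure. This contradiction shows that $\nu''=0$.

Hence $\pi_*\nu$ is $U$-invariant. It gives no mass to periodic $U$-orbits, because the lattices on them have a vector on the horizontal axis. By Dani's theorem \cite{Da} it is a multiple of Haar measure.
\end{proof}

\section{Cubes of Periodic Continued Fractions}

Fix $\kappa$, a word $\w$, and real numbers $\eps>0$ and $L_1>0$.

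\begin{definition}
A quadratic irrational $\xi$ is \emph{deviant} if $L(\xi)\le L_1$ and $\xi$ is not $(\w,\eps)$-typical. A finite set of primes with product $n$ is \emph{good} if, in every $\kappa$-cube of level $n$, the proportion of deviant members is at most $\eps$.
\end{definition}

A finite set that contains a good set is good, because its cubes are disjoint unions of cubes of the smaller level.

\begin{theorem}\label{main}
Let $\fm$ be admissible. For $\fm$-almost every $P$, the set $P\cap[1,j]$ is good for all large $j$.
\end{theorem}

\begin{proof}
Let $\mathcal E$ be the set of $P$ for which no $P\cap[1,j]$ is good, and suppose that $\fm(\mathcal E)>0$. For $P\in\mathcal E$ and $j\ge1$, let $n$ be the product of the primes in $P\cap[1,j]$. Choose $\xi$, depending only on $n$, so that more than a proportion $\eps$ of the cube $(m^\kappa\xi)_{m\mid n}$ is deviant.

Embed $\Z+\Z\xi$, and its sublattices $\Z+\Z p^\kappa\xi$ for $p\mid n$, in $\R^2$ as in Section \ref{lattices}. This tuple has a closed $g_t$-orbit. Take the invariant probability measure on that orbit, and choose the $\Lambda_p$ for $p\nmid n$ uniformly and independently. This defines a $g_t$-invariant probability measure $\rho_n$ on $\YY$.

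For $m\mid n$, the measure $(\iota_m)_*\rho_n$ lies over the closed orbit of $\Z+\Z m^\kappa\xi$. By \eqref{roof}, its section measure has mass at least $1/(2L(m^\kappa\xi)+2)$. The cylinder $[\w]$ of sequences in which $a_1,a_2,\ldots$ begins with $\w$ receives the fraction $\fr_\w(m^\kappa\xi)$ of this mass. Put
\[
\nu_j=\int_{\mathcal E}\delta_P\times\Bigl(2^{-\omega(n)}\sum_{m\mid n}(\iota_m)_*\rho_n\Bigr)\,d\fm(P),
\]
where $\omega(n)$ is the number of prime factors of $n$. This measure is invariant under $g_t$, and under $W_p$ for $p\le j$.

Let $\nu_j^\pm\le\nu_j$ be the contribution of the deviant members with $\pm(\fr_\w-\mu_G(\w))>\eps$. The section measures satisfy
\begin{equation}\label{bias}
\lambda_j^+(\hat\Sigma)+\lambda_j^-(\hat\Sigma)\ge\frac{\eps\,\fm(\mathcal E)}{2L_1+2},\qquad
\pm\bigl(\lambda_j^\pm[\w]-\mu_G(\w)\lambda_j^\pm(\hat\Sigma)\bigr)\ge\eps\lambda_j^\pm(\hat\Sigma).
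\end{equation}
By Lemma \ref{compact} we may pass to a subsequence along which the section measures of $\nu_j$ and $\nu_j^\pm$ converge, to $\lambda$ and $\lambda^\pm\le\lambda$. Since $[\w]$ is open and closed, \eqref{bias} holds for $\lambda^\pm$.

The limit $\nu$ of the $\nu_j$ is invariant under $g_t$ and every $W_p$, and its projection to $\PP$ is at most $\fm$. By Theorem \ref{rigid}, the law of $(a_i)$ under $\lambda$ is a multiple of the Gauss measure. That measure is ergodic, so the same is true for $\lambda^\pm$. Thus $\lambda^\pm[\w]=\mu_G(\w)\lambda^\pm(\hat\Sigma)$. The second inequality in \eqref{bias} now gives $\lambda^\pm=0$, which contradicts the first.
\end{proof}

\begin{corollary}\label{random}
If a sequence of random finite sets of primes converges in law to an admissible measure, then the probability that the set is good tends to $1$.
\end{corollary}

\begin{proof}
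For each $j$, the lower limit of this probability is at least $\fm\{P: P\cap[1,j]\text{ is good}\}$. Let $j\to\infty$.
\end{proof}

From now on we take $L_1=L_0$, the constant of Theorem \ref{large}.

\section{PCFs in Cosets of the $2$-Torsion Subgroup}

In this section $\kappa=1$. For a nonsquare discriminant $D>0$, let $P(D)$ be the set of odd primes that divide $D$ exactly once. For $p\in P(D)$ there is an invertible ideal $\fp=\bar\fp$ of $\OO_D$ with $\fp^2=p\OO_D$. Let $\Gamma(D)\subset\Cl(D)[2]$ be the subgroup generated by these ideals.

Apply Lemma \ref{cube} with $\fa_p=\fp\fa$. It shows that each coset of $\Gamma(D)$ is covered by a cube, with every class occurring equally often. So if $P(D)$ is good, at most a proportion $\eps$ of any union of such cosets is deviant.

\begin{theorem}\label{cosets}
Fix $\w$ and $\eps>0$. For all discriminants $D>0$ outside a set of density zero, and for every coset of $\Cl(D)[2]$ in $\Cl(D)$, at least a proportion $1-\eps$ of the classes in the coset are $(\w,\eps)$-typical.
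\end{theorem}

\begin{proof}
Choose $D\le X$ uniformly. As $X\to\infty$, the set $P(D)$ converges in law to the product measure in which an odd prime $p$ occurs with probability $(p-1)/p^2$. By Corollary \ref{random}, $P(D)$ is good for almost all $D$. By Theorem \ref{large}, for almost all $D$ every atypical class is deviant.
\end{proof}

\subsection{The case $B=0$}

\begin{theorem}\label{sqrt}
Let $a,b$ run over the coprime positive integers with $ab$ not a square, ordered by $ab$. Then the numbers $\sqrt{a/b}$ obey the Gauss--Kuzmin law.
\end{theorem}

\begin{proof}
Let $P$ be the set of primes that divide $ab$ exactly once, and let $n$ be their product. Fix $ab$ and the part $a'$ of $a$ that is prime to $n$. The corresponding numbers are $\sqrt{a/b}=m\cdot a'/\sqrt{ab}$ for $m\mid n$, so they form a cube.

As $X\to\infty$, the coprime pairs with $ab\le X$ become equidistributed among the primitive residue classes to any fixed modulus. So $P$ converges in law to the product measure in which $p$ occurs with probability $2(p-1)/(p(p+1))$. By Corollary \ref{random}, the deviant numbers have upper density at most $\eps$.

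The discriminant of $\sqrt{a/b}$ is $4ab$, and each discriminant arises from $X^{o(1)}$ pairs. By Theorem \ref{large}, the numbers with $L>L_0$ have density zero. So the numbers that are not $(\w,\eps)$-typical have upper density at most $\eps$. This set only grows as $\eps$ decreases, so its density is zero.
\end{proof}

\subsection{The case $C=-A$}

\begin{theorem}\label{recip}
Let $a,b$ run over the coprime positive integers with $a^2+4b^2$ not a square, ordered by $\max(a,b)$. Then the positive solutions of $x-1/x=a/b$ obey the Gauss--Kuzmin law.
\end{theorem}

\begin{proof}
The solution $\xi$ has discriminant $D=a^2+4b^2$. A set of pairs has density zero for the ordering by $\max(a,b)$ if and only if it has density zero for the ordering by $D$. We use the latter.

The numbers in question are exactly the quadratic irrationals $\xi>1$ of norm $-1$. Let $\mathcal R(D)\subset\Cl(D)$ be the set of their classes. Each such $\xi$ is reduced, and by Galois's theorem its period is a palindrome. A primitive cyclic word has at most two palindromic rotations. So each class in $\mathcal R(D)$ arises from one or two pairs $(a,b)$.

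We claim that the class of $\fa$ lies in $\mathcal R(D)$ if and only if $z\bar\fa=\fa$ for some $z$ of norm $-1$. If $\fa=\Z+\Z\xi$, take $z=\xi$. Conversely, $J(x)=z\bar x$ satisfies $J^2=-1$, so $\fa$ is a free $\Z[J]$-module with a basis $x,Jx$ over $\Z$. The ratio $\xi=Jx/x$ has norm $-1$, and one of $\pm\xi^{\pm1}$ exceeds $1$. This proves the claim.

The condition in the claim is preserved by $\fa\mapsto\fp\fa$ for $p\in P(D)$. So $\mathcal R(D)$ is a union of cosets of $\Gamma(D)$. Hence, if $P(D)$ is good, at most a proportion $2\eps$ of the pairs with $a^2+4b^2=D$ are deviant.

For a random pair with $D\le X$, the set $P(D)$ converges in law to a product measure in which a prime $p\equiv1\pmod4$ occurs with probability $2(p-1)/(p(p+1))$. There are $\gg X$ pairs, and $X^{o(1)}$ for each $D$. We conclude as in Theorem \ref{sqrt}.
\end{proof}

\section{PCFs with a Fixed Leading Coefficient}

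Lastly we take $\kappa=2$ and use split primes. Fix $A\ge1$. Consider the pairs $(B,C)\in\Z^2$ with $B^2+C^2\le R^2$ for which $D=B^2-4AC$ is a positive nonsquare. These are almost all of the pairs in the disc. Let $e_A(\w,\eps)$ be the upper limit, as $R\to\infty$, of the proportion of them for which
\[
\xi=\frac{-B+\sqrt D}{2A}
\]
is not $(\w,\eps)$-typical. The other root has the period of the number $\xi$ attached to $(-B,C)$, so it needs no separate treatment.

\begin{theorem}\label{leading}
There is a set $\mathcal N$ of positive integers of density one such that, for every $\w$ and every $\eps>0$,
\[
\lim_{A\to\infty,\ A\in\mathcal N}e_A(\w,\eps)=0 .
\]
\end{theorem}

\begin{proof}
We first order by discriminant. Let $\mathcal F_A(X)$ be the set of pairs $(D,B\bmod2A)$ with $0<D\le X$ a nonsquare and $B^2\equiv D\pmod{4A}$. Such a pair determines $\xi$ modulo $\Z$. As $X\to\infty$, each residue $B$ occurs $(1+o(1))X/4A$ times. Let $e'_A(\w,\eps)$ be the upper limit of the proportion of $\mathcal F_A(X)$ that is not $(\w,\eps)$-typical.

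Let $P(A,B)$ be the set of odd primes that divide $A$ exactly once and do not divide $B$. Let $n$ be their product. For $m\mid n$, define $B_m$ modulo $2A$ by
\[
B_m\equiv-B\pmod m,\qquad B_m\equiv B\pmod{2A/m}.
\]
Then $B_m^2\equiv D\pmod{4A}$, and the sets $\{(D,B_m):m\mid n\}$ partition $\mathcal F_A(X)$.

Each of these sets has the periods of a $2$-cube. Indeed, $\xi$ has the period of the $\OO_D$-ideal $\fb_B=\Z A+\Z(-B+\sqrt D)/2$. For $p\mid n$, the ideal $\fp=\Z p+\Z(-B+\sqrt D)/2$ is invertible, with $\fp\bar\fp=p\OO_D$ and $\fp\ne\bar\fp$. Comparing localizations gives
\[
m\,\fb_{B_m}=\fb_B\prod_{p\mid m}\bar\fp^{\,2}.
\]
Since $\fb_B/\fb_B\bar\fp^{\,2}$ is cyclic of order $p^2$, Lemma \ref{cube} applies.

The discriminant of $\xi$ is $D/c^2$ for some $c\mid A$. So by Theorem \ref{large} the proportion of $\mathcal F_A(X)$ with $L(\xi)>L_0$ tends to $0$. It follows that
\[
e'_A(\w,\eps)\le\eps+b(A),
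\]
where $b(A)$ is the proportion of residues $B$ modulo $2A$ for which $P(A,B)$ is not good.

Choose $A\le Y$ uniformly, and then $B$ modulo $2A$ uniformly. As $Y\to\infty$, the set $P(A,B)$ converges in law to the product measure in which an odd prime $p$ occurs with probability $(p-1)^2/p^3$. By Corollary \ref{random}, $b(A)$ has mean value zero. Since $e'_A(\w,\eps)$ only grows as $\eps$ decreases, it too has mean value zero. A diagonal argument over $\w$ and $\eps=1,1/2,1/3,\ldots$ gives a set $\mathcal N$ of density one along which every $e'_A(\w,\eps)$ tends to $0$.

Now return to the disc, and let $0<\eta<1$. The pairs with $|B|<\eta R$ form a proportion $O(\eta)$ of it. For large $R$ the other pairs map to $\mathcal F_A(2R^2)$, which has $(1+o(1))R^2$ elements. Given $D$, the inequality $|B^2-D|\le4AR$ confines $|B|$ to an interval of length $4A/\eta$. So the fibers of the map have $O(1/\eta)$ elements. Therefore
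\[
e_A(\w,\eps)\ll\eta+e'_A(\w,\eps)/\eta
\]
with an absolute implied constant. Let $A\to\infty$ in $\mathcal N$, and then let $\eta\to0$.
\end{proof}

\appendix
\section{Proof of the Dichotomy}

We prove Proposition \ref{dichotomy} by the method of Lindenstrauss \cite[\S7]{Li}, which rests on Ratner's shearing property of unipotent flows. See also \cite{EL1}. The only change is that recurrence is supplied by the involutions.

We use the leafwise measures of $\nu$ along $U$, which acts freely almost everywhere. These are Radon measures $\nu_y$ on $\R$ whose support contains $0$. They are defined up to scalars, for $y$ in a conull set $\Omega_0\subset\Omega$, and depend measurably on $y$. We normalize them by fixing the integral of a bump function at $0$. They have the following properties; see \cite[\S6]{EL1} and \cite[\S\S3--4]{Li}. Property (d) is the maximal inequality of Lindenstrauss and Rudolph \cite[Appendix]{Li}.
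\begin{enumerate}
\item[(a)] If $y,yu_s\in\Omega_0$, then $\nu_{yu_s}$ is proportional to the translate of $\nu_y$ by $-s$.
\item[(b)] Almost everywhere, $\nu_{W_py}=\nu_y$. For each $t$, almost everywhere, $\nu_{yg_t}$ is proportional to the image of $\nu_y$ under $s\mapsto e^ts$.
\item[(c)] The measure $\nu$ is $U$-invariant if and only if almost every $\nu_y$ is a multiple of Lebesgue measure.
\item[(d)] Let $\mathcal D\subset\Omega$ be measurable and let $\delta>0$. The set of $y$ for which
\[
\nu_y\{s\in[-r,r]:yu_s\in\mathcal D\}>\delta\,\nu_y[-r,r]
\]
for some $r>0$ has measure $O(\nu(\mathcal D)/\delta)$.
\end{enumerate}
We may assume that $\Omega_0$ is invariant under every $W_p$, and that $\nu_{W_py}=\nu_y$ throughout $\Omega_0$.

\begin{proof}[Proof of Proposition \ref{dichotomy}]
Let $\mathcal Z=\{y:\nu_y\{0\}>0\}$. By (b), this set is invariant under $g_t$ and the $W_p$, up to null sets. Let $\nu''$ and $\nu'$ be the restrictions of $\nu$ to $\mathcal Z$ and to its complement.

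The functions $y\mapsto\nu_y\{0\}/\nu_y[-r,r]$ are monotone in $r$. By (b) they all have the same distribution, so they agree almost everywhere. Letting $r\to0$ shows that $\nu_y$ is concentrated at $0$ for almost every $y\in\mathcal Z$. By (a), the $U$-orbit of such a $y$ contains no other point of $\Omega_0$. This proves the assertion about $\nu''$.

Let $\mathcal B$ be the set of $y\notin\mathcal Z$ for which $\nu_y$ is not proportional to its translate by any $r\ne0$. It suffices to show that $\nu(\mathcal B)=0$. For then, at $\nu'$-almost every $y$, the translations that preserve $\nu_y$ up to scalars form a nontrivial closed subgroup of $\R$. The flow multiplies this subgroup by $e^t$, so by Poincar\'e recurrence it is all of $\R$. Hence $\nu_y$ is proportional to $e^{\theta s}ds$ for some $\theta$. The flow rescales $\theta$ too, so $\theta=0$, and (c) applies to $\nu'$.

Suppose then that $\nu(\mathcal B)>0$. Up to null sets, $\mathcal B$ is invariant under $g_t$ and the $W_p$, and is a union of $U$-orbits. Restricting to it does not change the leafwise measures. So we may assume that $\nu(\mathcal B)=\nu(\Omega)=1$.

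\underline{Step 1: Good sets.} By Lusin's theorem, choose a compact set $\mathcal K\subset\mathcal B\cap\Omega_0$, of measure close to $1$, on which $y\mapsto\nu_y$ is continuous. For $0<\rho<1$ put
\begin{align*}
\Omega_1&=\{y\in\Omega_0:\nu_y\{s\in[-r,r]:yu_s\notin\mathcal K\}\le\tfrac15\nu_y[-r,r]\text{ for all }r>0\},\\
\Omega_2&=\{y\in\Omega_0:\nu_y[-\rho,\rho]\le\tfrac12\nu_y[-1,1]\}.
\end{align*}
By (d), and because $\nu_y\{0\}=0$, we can choose $\mathcal K$ and $\rho$ so that $\nu(\Omega_1\cap\Omega_2)>0.99$.

Let $\Omega_3$ be the set of $y$ such that, for every $t_0>0$, the times $t\in[0,t_0]$ with $yg_{-t}\notin\Omega_1\cap\Omega_2$ have measure at most $t_0/10$. The maximal ergodic theorem gives $\nu(\Omega_3)>0$. Remove a null set from $\Omega_3$, so that each $y\in\Omega_3$ satisfies the scaling rule in (b) for almost every $t$, and its lattice has no nonzero vector on an axis.

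\underline{Step 2: Two nearby points.} Fix $j$. Write $y\equiv y'$ if the two points agree after the $\Lambda_p$ with $p>j$ are forgotten. Choose a subset of $\Omega_3$ of positive measure whose image in the corresponding finite cover of $\XX$ is very small.

For some infinite $P$, this subset has positive measure for the fiber measure $\nu_P$, and $\nu_P$ is invariant under the infinite group generated by the $\iota_p$ with $p\in P$. So two distinct translates of the subset meet. We obtain $y,y'\in\Omega_3$, with the same $P$, such that $y'=\iota_ny$ for a product $n>1$ of primes in $P$, and
\[
y'\equiv yh,\qquad h=\begin{bmatrix}1+a&b\\c&1\end{bmatrix},\qquad|a|,|b|,|c|<1/j.
\]

We have $(a,b)\ne(0,0)$. Otherwise a scalar multiple of $u_c$ would map the lattice $\Lambda$ of $y$ onto a sublattice with nontrivial cyclic quotient. This endomorphism of $\Lambda$ is not a scalar, and it has a repeated eigenvalue, so its eigenline is rational. Then $\Lambda$ would have a nonzero vector on the horizontal axis.

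\underline{Step 3: Choice of a time.} Put $y_t=yg_{-t}$ and $y'_t=y'g_{-t}$. Then $y'_t\equiv y_th_t$, where $h_t$ is obtained from $h$ by replacing $b,c$ with $b_t=e^tb$ and $c_t=e^{-t}c$. Put
\[
S_t=\min(|a|^{-1},|b_t|^{-1/2}),\qquad t_0=\log S_0,\qquad\psi(t)=t+\log S_t .
\]
Then $t_0\to\infty$ as $j\to\infty$. For $t\in[0,t_0]$ we have $|b_t|\le1/S_0$ and $0\le\psi(t)\le2t_0$. The function $\psi$ is piecewise linear with slopes $1$ and $1/2$.

We choose $t\in[0,t_0]$ so that:
\begin{enumerate}
\item[(i)] $y_t,y'_t\in\Omega_1$;
\item[(ii)] $yg_{-\psi(t)}\in\Omega_2$;
\item[(iii)] either $|b_t|^{1/2}\le|a|/2$ or $|a|\le\rho|b_t|^{1/2}/2$.
\end{enumerate}
These conditions exclude sets of times of measure at most $t_0/5$, $2t_0/5$, and $2\log(4/\rho)$, respectively. So for large $j$ they hold on a set of times of positive measure. By (ii) and the scaling rule, we may choose $t$ so that also
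\begin{equation}\label{double}
\nu_{y_t}[-\rho S_t,\rho S_t]\le\tfrac12\nu_{y_t}[-S_t,S_t].
\end{equation}

\underline{Step 4: Shearing.} We have $\nu_{y'_t}=\nu_{y_t}$. By (i) and \eqref{double}, there is an $s$ with $\rho S_t\le|s|\le S_t$ such that both $z_j=y_tu_s$ and $z'_j=y'_tu_s$ lie in $\mathcal K$. Since $z'_j=\iota_nz_j$, we have $\nu_{z'_j}=\nu_{z_j}$. Moreover
\[
z'_j\equiv z_j\,u_{-s}h_tu_s,\qquad
u_{-s}h_tu_s=\begin{bmatrix}1+a+b_ts&b_t\\c_t-as-b_ts^2&1-b_ts\end{bmatrix}.
\]
Here $|b_ts|\le|b_t|^{1/2}\le S_0^{-1/2}$. By (iii), one of the terms $as$ and $b_ts^2$ dominates the other, and so $\rho^2/2\le|as+b_ts^2|\le2$.

Let $j\to\infty$ along a subsequence. We get points $z,z'\in\mathcal K$ with $z'=zu_r$ for some $r\ne0$. By continuity on $\mathcal K$ we have $\nu_{z'}=\nu_z$. By (a), $\nu_z$ is then proportional to a nontrivial translate of itself. This contradicts $z\in\mathcal B$.
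\end{proof}

\begin{thebibliography}{ELMV2}

\bibitem[Aka]{Aka} M. Aka, \emph{Continued fractions of arithmetic sequences of quadratics}, Expo. Math. \textbf{38} (2020), 397--406.

\bibitem[AE]{AE} M. Aka and M. Einsiedler, \emph{Duke's theorem for subcollections}, Ergodic Theory Dynam. Systems \textbf{36} (2016), 335--342.

\bibitem[AG]{AG} M. Aka and S. Gonen Cohen, \emph{Equidistribution of Hecke neighbours and continued fraction patterns}, arXiv:2611.15558.

\bibitem[AS]{AS} M. Aka and U. Shapira, \emph{On the evolution of continued fractions in a fixed quadratic field}, J. Anal. Math. \textbf{134} (2018), 335--397.

\bibitem[Ar1]{Ar1} V. I. Arnold, \emph{Continued fractions of square roots of rational numbers and their statistics}, Uspekhi Mat. Nauk \textbf{62} (2007), no.~5, 3--14.

\bibitem[Ar2]{Ar2} V. I. Arnold, \emph{Statistics of the periods of continued fractions for quadratic irrationals}, Izv. Ross. Akad. Nauk Ser. Mat. \textbf{72} (2008), no.~1, 3--38.

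\bibitem[BK]{BK} J. Bourgain and A. Kontorovich, \emph{Beyond expansion III: reciprocal geodesics}, arXiv:1610.07260.

\bibitem[BL]{BL} J. Bourgain and E. Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math. Phys. \textbf{233} (2003), 153--171.

\bibitem[BEJ]{BEJ} B. W. Brock, N. D. Elkies, and B. W. Jordan, \emph{Periodic continued fractions over $S$-integers in number fields and Skolem's $p$-adic method}, Acta Arith. \textbf{197} (2021).

\bibitem[Da]{Da} S. G. Dani, \emph{Invariant measures of horospherical flows on noncompact homogeneous spaces}, Invent. Math. \textbf{47} (1978), 101--138.

\bibitem[Du]{Du} W. Duke, \emph{Hyperbolic distribution problems and half-integral weight Maass forms}, Invent. Math. \textbf{92} (1988), 73--90.

\bibitem[EL1]{EL1} M. Einsiedler and E. Lindenstrauss, \emph{Diagonal actions on locally homogeneous spaces}, in Homogeneous flows, moduli spaces and arithmetic, Clay Math. Proc. \textbf{10}, 2010, 155--241.

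\bibitem[EL2]{EL2} M. Einsiedler and E. Lindenstrauss, \emph{Rigidity of non-maximal torus actions, unipotent quantitative recurrence, and Diophantine approximations}, arXiv:2307.04163.

\bibitem[ELMV1]{ELMV1} M. Einsiedler, E. Lindenstrauss, Ph. Michel, and A. Venkatesh, \emph{Distribution of periodic torus orbits on homogeneous spaces}, Duke Math. J. \textbf{148} (2009), 119--174.

\bibitem[ELMV2]{ELMV2} M. Einsiedler, E. Lindenstrauss, Ph. Michel, and A. Venkatesh, \emph{The distribution of closed geodesics on the modular surface, and Duke's theorem}, Enseign. Math. \textbf{58} (2012), 249--313.

\bibitem[EW]{EW} M. Einsiedler and T. Ward, \emph{Ergodic theory with a view towards number theory}, Springer, 2011.

\bibitem[Go]{Go} E. P. Golubeva, \emph{On the length of the period of a quadratic irrationality}, Math. USSR-Sb. \textbf{51} (1985), 119--128.

\bibitem[HR]{HR} H. Halberstam and H.-E. Richert, \emph{Sieve methods}, Academic Press, 1974.

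\bibitem[HM]{HM} G. Harcos and Ph. Michel, \emph{The subconvexity problem for Rankin--Selberg $L$-functions and equidistribution of Heegner points. II}, Invent. Math. \textbf{163} (2006), 581--655.

\bibitem[Le]{Le} E. Yu. Lerner, \emph{Statistics of incomplete quotients of continued fractions of quadratic irrationalities}, arXiv:0810.0718.

\bibitem[Li]{Li} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, with an appendix joint with D. Rudolph, Ann. of Math. \textbf{163} (2006), 165--219.

\bibitem[Pol]{Pol} M. Pollicott, \emph{Distribution of closed geodesics on the modular surface and quadratic irrationals}, Bull. Soc. Math. France \textbf{114} (1986), 431--446.

\bibitem[Pop]{Pop} A. A. Popa, \emph{Central values of Rankin $L$-series over real quadratic fields}, Compos. Math. \textbf{142} (2006), 811--866.

\bibitem[Sa]{Sa} P. Sarnak, \emph{Reciprocal geodesics}, in Analytic number theory, Clay Math. Proc. \textbf{7}, 2007, 217--237.

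\bibitem[Se]{Se} C. Series, \emph{The modular surface and continued fractions}, J. London Math. Soc. \textbf{31} (1985), 69--80.

\bibitem[Us]{Us} A. V. Ustinov, \emph{Spin chains and Arnold's problem on the Gauss--Kuz'min statistics for quadratic irrationals}, Sb. Math. \textbf{204} (2013), 762--779.

\end{thebibliography}

\end{document}
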